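\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Md}{\mathcal{M}_d}
\newcommand{\Dbar}{\overline{D}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\hcrit}{h_{\mathrm{crit}}}
\newcommand{\hhat}{\hat{h}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title[Totally $p$-adic post-critically finite maps]{A finiteness theorem for totally $p$-adic post-critically finite maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be any prime, and let $d\geq 2$. We show that, flexible Latt\`es maps aside, only finitely many conjugacy classes of post-critically finite rational maps of degree $d$ are totally $p$-adic, and that the critical height is bounded away from zero on the totally $p$-adic classes which are not post-critically finite. The same holds if we ask only that a fixed positive proportion of the Galois conjugates be defined over a given finite extension of $\QQ_p$. For polynomials, the finite set and the height gap are effectively computable. The proof shows that a long critical orbit of small height would force the existence of a map over a $p$-adic field with a critical orbit dense in its Berkovich Julia set, and that there is no such map.
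\end{abstract}

\maketitle

\section{Introduction}

A rational map $f:\PP^1\to\PP^1$ of degree $d\geq 2$ is \emph{post-critically finite} if each of its critical points has a finite forward orbit. These maps are the special points of the moduli space $\Md$ of rational maps up to conjugacy, and one would like to know over which fields they can be defined.

The flexible Latt\`es maps form one-parameter families of examples, but the remaining ones are rigid, and hence algebraic, by a theorem of Thurston \cite{dh}. They also form a set of bounded height. This is due to Ingram \cite{ingram:poly} for polynomials, and to Benedetto, Ingram, Jones, and Levy \cite{bijl} in general. By Northcott's theorem, only finitely many of them are defined over any one number field. Over an infinite extension of $\QQ$ a height bound is not enough, and what is known concerns polynomials. Noytaptim and Petsche \cite{np} determined the totally real $c$ for which $z^d+c$ is post-critically finite, and Sano \cite{sano} has studied the same family over CM fields. Ingram and Mello \cite{im} proved finiteness for polynomials over the cyclotomic closure of a number field, and Zhang \cite{zhang} proved finiteness, together with a height gap, over its maximal abelian extension.

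Besides the totally real and the abelian fields, there is a third classical kind of infinite extension over which the Weil height is known to have a gap. An algebraic number is \emph{totally $p$-adic} if its minimal polynomial splits over $\QQ_p$, and the gap for these numbers is a theorem of Bombieri and Zannier \cite{bz}. Their argument adapts easily to the quadratic family. If $z^2+c$ is post-critically finite, then $c$ is an algebraic integer, of degree $D$ say, whose conjugates lie in the Mandelbrot set. That set has transfinite diameter $1$, so the discriminant of $c$ has absolute value $\exp(o(D^2))$. If $c$ is totally $p$-adic, then at least $D^2/p-D$ ordered pairs of distinct conjugates are congruent modulo $p$, and each pair contributes a factor of $p$ to the discriminant. So $D$ is bounded, and there are only finitely many such $c$.

In this note we prove the corresponding statement for all rational maps and all primes. Write $\hhat_f$ for the canonical height attached to $f\in\Qbar(z)$. Silverman's \emph{critical height} is
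\[\hcrit(f)=\sum_{c}\hhat_f(c),\]
where $c$ runs over the critical points of $f$ with multiplicity. It is a function on $\Md(\Qbar)$ which vanishes exactly at the post-critically finite classes. For a number field $K$ and a finite extension $L\subseteq\CC_p$ of $\QQ_p$, set
\[\rho_L(K)=\frac{\#\{\text{embeddings }K\to L\}}{[K:\QQ]}.\]
For $\alpha\in\Md(\Qbar)$ we write $\QQ(\alpha)$ for the field of moduli and put $\rho_L(\alpha)=\rho_L(\QQ(\alpha))$. This is the proportion of the Galois conjugates of $\alpha$ which lie in $\Md(L)$.

\begin{theorem}\label{th:main}
Let $d\geq 2$, let $p$ be a prime, let $L/\QQ_p$ be a finite extension, and let $\rho>0$. Then there is an $\epsilon>0$ such that the classes $\alpha\in\Md(\Qbar)$ which are not flexible Latt\`es, and which satisfy
\[\hcrit(\alpha)<\epsilon\qquad\text{and}\qquad\rho_L(\alpha)\geq\rho,\]
are finite in number and all post-critically finite.
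\end{theorem}

We say that a field $E\subseteq\Qbar$ has \emph{bounded local degrees at $p$} if $[K_w:\QQ_p]$ is bounded as $K$ ranges over the number fields in $E$, and $w$ over the places of $K$ above $p$. Examples are the field of all totally $p$-adic numbers, and the compositum of all of its extensions of degree at most $B$. The second of these contains every number field of degree at most $B$. Fix an embedding of $\Md$ in a projective space over $\QQ$, and let $h$ be the resulting Weil height.

\begin{corollary}\label{cor:fields}
Suppose that $E$ has bounded local degrees at some prime. Then, apart from the flexible Latt\`es maps, $\Md(E)$ contains only finitely many post-critically finite classes. Moreover, there is a $\kappa>0$ such that
\[\hcrit(\alpha)\geq\kappa\max\{1,h(\alpha)\}\]
for every $\alpha\in\Md(E)$ which is not post-critically finite.
\end{corollary}

Since $\rho$ may be arbitrarily small, Theorem~\ref{th:main} also restricts the way a prime decomposes in the field of moduli of any post-critically finite map.

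\begin{corollary}\label{cor:primes}
Let $\alpha_1,\alpha_2,\ldots\in\Md(\Qbar)$ be distinct post-critically finite classes, none of them flexible Latt\`es. Then for every prime $p$, the number of primes of $\QQ(\alpha_j)$ above $p$ is $o([\QQ(\alpha_j):\QQ])$ as $j\to\infty$.
\end{corollary}

Small critical height implies bounded Weil height \cite{ingram:poly, ingram:rat}, and so Theorem~\ref{th:main} reduces to a statement about maps of bounded height. That statement involves only one critical point, and it is effective. Here $h(f)$ is the height of the point of $\PP^{2d+1}$ formed by the coefficients of $f$.

\begin{theorem}\label{th:orbit}
Let $d$, $L$, and $\rho$ be as in Theorem~\ref{th:main}, and let $H\geq 0$. There are effectively computable constants $N$ and $\epsilon>0$, depending only on these data, with the following property. Let $K$ be a number field with $\rho_L(K)\geq\rho$, let $f\in K(z)$ have degree $d$ and $h(f)\leq H$, and let $c\in\PP^1(K)$ be a critical point of $f$ with $\hhat_f(c)<\epsilon$. Then the forward orbit of $c$ has at most $N$ points.
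\end{theorem}

\begin{corollary}\label{cor:effective}
If Theorem~\ref{th:main} is restricted to conjugacy classes of polynomials, then $\epsilon$ and the finite set of classes are effectively computable. In particular, there is an algorithm which, given $d$ and $p$, lists the totally $p$-adic classes of post-critically finite polynomials of degree $d$.
\end{corollary}

It is worth saying where the difficulty lies. When $f$ has good reduction above $p$, one may count congruences within a critical orbit, much as we did above with the conjugates of $c$. This covers post-critically finite polynomials when $p$ is large in terms of $d$, but polynomials at small primes, and rational maps in general, can have bad reduction. For a single map $f$, Fili and Miner \cite{fm} and Pottmeyer \cite{pottmeyer} obtain a gap for $\hhat_f$ on totally $p$-adic fields provided that the Berkovich Julia set is not contained in $\PP^1(L)$. In our problem the map varies, and this proviso can fail. Indeed, Theorem~\ref{th:orbit} is false for points which are not critical. Nor is the problem purely local, since infinitely many post-critically finite classes can be defined over one $p$-adic field. Examples of both kinds are given in Section~\ref{sec:examples}.

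The proof has a global and a local half. Globally, we show that a long initial segment of the critical orbit comes close to filling out the Julia set for most embeddings $K\to\CC_p$, uniformly in $f$. We use determinants of forms built from the iterates of $f$, a technique taken from work of Baker \cite{baker}, Baker and Rumely \cite{br}, and Looper \cite{looper}. The critical orbit also serves as a supply of small points in \cite{im, zhang}. Locally, we show that no critical orbit of a map over $L$ is dense in the Berkovich Julia set. This rests on Rivera-Letelier's structure theory, and on a conflict between recurrent critical points and discrete value groups which appears for polynomials in work of Kiwi \cite{kiwi} and Trucco \cite{trucco}. The two halves are joined by the local compactness of $L$.

\section{Preliminaries and lemmas}

We fix $d\geq 2$ and the prime $p$. For a place $v\in M_\QQ$, let $\CC_v$ be the completion of an algebraic closure of $\QQ_v$. The symbol $[r]_v$ stands for $r$ if $v$ is archimedean, and for $1$ if not. We write $\|\cdot\|$ for the largest absolute value of a coordinate of a vector, or of a coefficient of a form or a pair of forms. Points of $\PP^1$ are denoted by lower-case letters, and non-zero vectors representing them by the corresponding capitals.

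A \emph{lift} of a map $f\in\CC_v(z)$ of degree $d$ is a pair $F=(F_0,F_1)$ of binary forms of degree $d$ with $f(z)=F_0(z,1)/F_1(z,1)$. We always scale lifts so that $\|F\|\geq 1$, and we write $F^n=(F^n_0,F^n_1)$ for the $n$th iterate. Set
\[m(F)=\log\big([d+1]_v\|F\|\big)+\log\frac{[(2d)!]_v\|F\|^{2d}}{|\Res(F)|},\]
noting that both terms are non-negative, and let
\[G_F(X)=\lim_{n\to\infty}d^{-n}\log\|F^n(X)\|.\]
The first lemma is standard, but we need to know how its constants depend on $F$.

\begin{lemma}\label{lem:green}
The limit $G_F(X)$ exists, and for all $n\geq 0$ we have
\begin{equation}\label{eq:green}
\big|\log\|F^n(X)\|-d^nG_F(X)\big|\leq\frac{m(F)}{d-1}.
\end{equation}
If $v=p$ and $R>0$, then $G_F(X)$ is a uniformly continuous function of $(F,X)$ on the set where $m(F)\leq R$ and $\|X\|=1$, with a computable modulus of continuity.
\end{lemma}

\begin{proof}
The triangle inequality gives $\|F(X)\|\leq[d+1]_v\|F\|\,\|X\|^d$. In the other direction, Cramer's rule provides identities
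\[\Res(F)X_i^{2d-1}=A_iF_0+B_iF_1\qquad(i=0,1),\]
where $A_i$ and $B_i$ are forms of degree $d-1$ whose coefficients are cofactors of the Sylvester matrix. Hence
\[|\Res(F)|\,\|X\|^d\leq[(2d)!]_v\|F\|^{2d-1}\|F(X)\|.\]
So $\log\|F(X)\|$ is within $m(F)$ of $d\log\|X\|$. A telescoping sum gives the existence of the limit and the case $n=0$ of \eqref{eq:green}. The other cases follow from $G_F(F(X))=dG_F(X)$.

On the set in the second claim, $d^{-n}\log\|F^n(X)\|$ is within $d^{-n}R$ of $G_F(X)$, and $\|F^n(X)\|\geq\exp(-(d^n+1)R)$. The coordinates of $F^n(X)$ are polynomials over $\ZZ$ in the coordinates of $X$ and the coefficients of $F$, all of which have absolute value at most $\exp(R)$. By the ultrametric inequality, $\|F^n(X)\|$ is unchanged when $(F,X)$ moves by less than an amount computable from $d$, $n$, and $R$.
\end{proof}

For a binary form $\Phi$ of degree $k$ over $\CC_v$, and $x\in\PP^1(\CC_v)$, put
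\[|\Phi|_F(x)=|\Phi(X)|\exp(-kG_F(X)),\qquad\|\Phi\|_F=\sup_{x\in\PP^1(\CC_v)}|\Phi|_F(x).\]
The first quantity is independent of the choice of $X$, and is multiplicative in $\Phi$. By \eqref{eq:green},
\begin{equation}\label{eq:iterates}
\|F^n_i\|_F\leq\exp\left(\frac{m(F)}{d-1}\right)\qquad(n\geq 0,\ i=0,1).
\end{equation}
Now let $n\geq 1$ and $k=d^n-1$. For $0\leq a\leq k$, with base $d$ expansion $a=\sum a_jd^j$, define a form of degree $k$ by
\[\Psi_a=\prod_{j=0}^{n-1}(F_0^j)^{a_j}(F_1^j)^{d-1-a_j}.\]

\begin{lemma}\label{lem:basis}
The forms $\Psi_0,\ldots,\Psi_k$ are a basis for the forms of degree $k$, and $\|\Psi_a\|_F\leq\exp(n\,m(F))$ for all $a$.
\end{lemma}

\begin{proof}
The bound follows from \eqref{eq:iterates}. Since $\Res(F)\neq 0$, every form of degree at least $2d-1$ lies in the ideal $(F_0,F_1)$. Applying this repeatedly, we see that the forms of degree $d^n-1$ are spanned by the products $P\cdot(Q\circ F)$, with $P$ a monomial of degree $d-1$ and $Q$ a form of degree $d^{n-1}-1$. By induction on $n$ the $\Psi_a$ span, and there are $k+1$ of them.
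\end{proof}

It follows that if $x_0,\ldots,x_k\in\PP^1(\CC_v)$ are distinct, then $\det(\Psi_a(X_i))\neq 0$, and we may set
\[\delta_F(x_0,\ldots,x_k)=\log\big|\det(\Psi_a(X_i))\big|-k\sum_{i=0}^kG_F(X_i).\]

For $s\geq 1$, we call a non-empty set $S\subseteq\PP^1(\CC_p)$ \emph{$s$-deficient} for $F$ if there are a form $\Phi$ of degree $s$ over $\CC_p$ and a point $z\in\PP^1(\CC_p)$ with
\begin{equation}\label{eq:deficient}
\sup_{x\in S}|\Phi|_F(x)<\frac12|\Phi|_F(z).
\end{equation}
We call $S$ \emph{deficient} if it is $s$-deficient for some $s$. Since $\Phi$ may be replaced by a power, it is enough for this that $\sup_S|\Phi|_F<\|\Phi\|_F$ for some $\Phi$. The next lemma says that deficient sets have very small determinants.

\begin{lemma}\label{lem:det}
Let $k=d^n-1$, and let $x_0,\ldots,x_k\in\PP^1(\CC_v)$ be distinct. Then
\begin{equation}\label{eq:det trivial}
\delta_F(x_0,\ldots,x_k)\leq(k+1)\,n\,\big(m(F)+\log[d]_v\big).
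\end{equation}
Furthermore, for any $s\geq 1$ and $R>0$ there are computable constants $\gamma>0$ and $k_0$, depending only on $d$, $p$, $s$, and $R$, such that
\begin{equation}\label{eq:det gain}
\delta_F(x_0,\ldots,x_k)\leq(k+1)\,n\,m(F)-\gamma k^2
\end{equation}
whenever $v=p$, $m(F)\leq R$, $k\geq k_0$, and $\{x_0,\ldots,x_k\}$ is $s$-deficient.
\end{lemma}

\begin{proof}
Expanding the determinant, we obtain \eqref{eq:det trivial} from Lemma~\ref{lem:basis} and the estimate $(k+1)!\leq d^{n(k+1)}$.

For the second claim, let $\Phi$ be a form of degree $s$ with $|\Phi|_F(x_i)<\frac12\|\Phi\|_F$ for all $i$. Choose $z$ with $|\Phi|_F(z)>\frac34\|\Phi\|_F$, and take $\|Z\|=1$. We have $|G_F|\leq R$ on vectors of norm $1$, and $\|\Phi\|$ is the maximum of $|\Phi|$ on such vectors, so
\[|\Phi(Z)|>\tfrac34\exp(-2sR)\|\Phi\|.\]
By Lemma~\ref{lem:green} we can compute a power $\tau$ of $1/p$, depending only on $d$, $p$, $s$, and $R$, such that $\tau<\frac34\exp(-2sR)$, and such that $\|Y-Z\|\leq\tau$ implies $s|G_F(Y)-G_F(Z)|\leq\log\frac98$. For these $Y$ we have $|\Phi(Y)|=|\Phi(Z)|$, and therefore
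\[|\Phi|_F(y)\geq\tfrac23\|\Phi\|_F.\]

Let $\mathcal{O}$ be the valuation ring of $\CC_p$, and complete $Z$ to a basis $Z,Z'$ of $\mathcal{O}^2$. If $Q$ is a form of degree $r$, then the largest coefficient of the polynomial $Q(Z+tZ')$ in $t$ has absolute value $\|Q\|$. So there is a $Y=Z+tZ'$ with $|t|\leq\tau$ and $|Q(Y)|\geq\tau^r\|Q\|$. For every $j\geq 0$ it follows that
\[\|\Phi^jQ\|_F\geq\left(\tfrac23\|\Phi\|_F\right)^j\tau^r\exp(-rR)\|Q\|,\]
while
\[|\Phi^jQ|_F(x_i)\leq\left(\tfrac12\|\Phi\|_F\right)^j\exp(rR)\|Q\|.\]
Let $b$ be an integer with $(4/3)^b\geq 2\exp(2R)/\tau$. If $j\geq br$, then the last two inequalities give
\begin{equation}\label{eq:small forms}
|\Phi^jQ|_F(x_i)\leq 2^{-r}\|\Phi^jQ\|_F\qquad(0\leq i\leq k).
\end{equation}

Now suppose that $k\geq k_0=2s(sb+1)$, and take $j=\lceil bk/(sb+1)\rceil$ and $r=k-sj$. Then
\[\frac{k}{2(sb+1)}\leq r\leq\frac{k}{sb+1},\]
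and in particular $j\geq br$. The forms $\Phi^jQ$ with $\deg Q=r$ make up a subspace $W$, of dimension $r+1$, of the forms of degree $k$. By Gaussian elimination, pivoting each time on an entry of largest absolute value, some matrix in $\mathrm{GL}_{k+1}(\mathcal{O})$ carries $\Psi_0,\ldots,\Psi_k$ to a basis $\Psi'_0,\ldots,\Psi'_k$ with $\Psi_0',\ldots,\Psi_r'\in W$. This does not change the absolute value of the determinant, and we still have $\|\Psi'_a\|_F\leq\exp(n\,m(F))$ by the ultrametric inequality. Expanding the new determinant, and using \eqref{eq:small forms} for $\Psi_0',\ldots,\Psi_r'$, we get
\[\delta_F(x_0,\ldots,x_k)\leq(k+1)\,n\,m(F)-r(r+1)\log 2.\]
This proves \eqref{eq:det gain} with $\gamma=(\log 2)/(2sb+2)^2$.
\end{proof}

We next sum over all places. Given a number field $K$, we abbreviate
\[\sideset{}{'}\sum_\sigma=\frac{1}{[K:\QQ]}\sum_{v\in M_\QQ}\ \sum_{\sigma:K\to\CC_v}.\]
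Let $f\in K(z)$ have degree $d$ and $h(f)\leq H$, and let $F$ be a lift over $K$ with some coefficient equal to $1$. Then $\|\sigma F\|\geq 1$ for every $\sigma$, and the product formula gives
\begin{equation}\label{eq:M}
\sideset{}{'}\sum_\sigma m(\sigma F)\leq M,\qquad\text{where }M=(2d+1)H+\log\big((d+1)(2d)!\big).
\end{equation}
For $X\in K^2$ we also have the usual decomposition $\hhat_f(x)=\sum'_\sigma G_{\sigma F}(\sigma X)$; see \cite[Section~5.9]{ads}.

\begin{lemma}\label{lem:global}
Let $f$ and $F$ be as above, and let $s$, $R$, $\gamma$, and $k=d^n-1\geq k_0$ be as in Lemma~\ref{lem:det}. Let $x_0,\ldots,x_k\in\PP^1(K)$ be distinct, and let $\beta$ be the proportion of embeddings $\sigma:K\to\CC_p$ for which $m(\sigma F)\leq R$ and $\{\sigma x_0,\ldots,\sigma x_k\}$ is $s$-deficient for $\sigma F$. Then
\[\beta\leq\frac{2}{\gamma}\left(\frac{n(M+\log d)}{k}+\max_i\hhat_f(x_i)\right).\]
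\end{lemma}

\begin{proof}
Choose the $X_i$ in $K^2$, so that $\det(\Psi_a(X_i))$ is a non-zero element of $K$. By the product formula, Lemma~\ref{lem:det}, and \eqref{eq:M},
\begin{eqnarray*}
-k\sum_{i=0}^k\hhat_f(x_i)&=&\sideset{}{'}\sum_\sigma\delta_{\sigma F}(\sigma x_0,\ldots,\sigma x_k)\\
&\leq&(k+1)\,n\,(M+\log d)-\beta\gamma k^2.
\end{eqnarray*}
The claim follows, since $k+1\leq 2k$.
\end{proof}

We turn now to the local half of the argument. A map $f\in\CC_p(z)$ of degree at least $2$ acts continuously on the Berkovich projective line. This is a compact Hausdorff space containing $\PP^1(\CC_p)$, in which any two points are joined by an arc whose interior avoids $\PP^1(\CC_p)$. The Berkovich Julia set $J$ of $f$ is non-empty and compact, it satisfies $f^{-1}(J)=J=f(J)$, and it contains no attracting periodic point. Its complement is the Fatou set. We will use two theorems of Rivera-Letelier.
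\begin{enumerate}
\item[(R1)] $J$ is the closure of the set of repelling periodic points. These are of two kinds. The first are the periodic points in $\PP^1(\CC_p)$ whose multiplier has absolute value greater than $1$. The second are the type~II points, of period $q$ say, such that $f^q$ has reduction of degree at least $2$ once the point is moved to the Gauss point. See \cite[Theorem~10.88]{br}.
\item[(R2)] If $\Omega$ is a connected component of the Fatou set with $f(\Omega)=\Omega$, then either $f$ is injective on $\Omega$, or every orbit in $\Omega$ converges to an attracting fixed point $y\in\Omega\cap\PP^1(\CC_p)$. See \cite[Theorem~9.14]{benedetto}.
\end{enumerate}

\begin{lemma}\label{lem:julia}
Let $F$ be a lift of $f\in\CC_p(z)$, and let $T\subseteq\PP^1(\CC_p)$ be non-empty and compact. If $T$ is not deficient for $F$, then $J\subseteq T$.
\end{lemma}

\begin{proof}
Since $T$ is closed in the Berkovich line, it is enough by (R1) to show that $T$ contains every repelling periodic point. If $F$ is replaced by $\lambda A^{-1}\circ F^q\circ A$, with $\lambda\in\CC_p^*$ and $A\in\mathrm{GL}_2(\CC_p)$, then $G_F$ is replaced by $G_F\circ A$ plus a constant. So the hypothesis is unaffected when we scale the lift, change coordinates, or pass to an iterate, and we need only consider fixed points.

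Suppose first that $0\notin T$ is a fixed point with multiplier $\mu$, where $|\mu|>1$. Scale $F$ so that $F(0,1)=(0,1)$. Then $\Phi_n=F_0^n/X_0$ is a form, and $|\Phi_n|_F(0)=|\mu|^n$. On the other hand, $|X_0|_F$ is bounded away from $0$ on $T$, so by \eqref{eq:iterates} the functions $|\Phi_n|_F$ are bounded on $T$ independently of $n$. This makes $T$ deficient, which is a contradiction.

It remains to exclude repelling points of type~II. Suppose that $\|F\|=1$ and that the reduction $\bar f$ of $f$ has degree $e\geq 2$. Write $\bar F=A_1g$, where $A_1$ is a non-zero form and $g$ is a coprime pair of forms of degree $e$ over the residue field. By induction, $F^n$ reduces to $A_ng^n$ for some non-zero form $A_n$. By compactness, there are linear forms $\ell_1,\ldots,\ell_u$ of norm $1$ such that every $x\in T$ satisfies $|\ell_i(X)|\leq\|X\|/p$ for some $i$. Such an $x$ reduces to the zero $a_i$ of $\bar\ell_i$.

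Given $n$, choose a linear form $\ell$ of norm $1$ whose reduction vanishes at none of the points $\bar f^n(a_i)$. The reduction of $\ell\circ F^n$ is $A_n\cdot(\bar\ell\circ g^n)$, and the second factor has degree $e^n$ and vanishes at none of the $a_i$. Splitting $\ell\circ F^n$ into linear factors of norm $1$, we can therefore write
\[\ell\circ F^n=PQ,\qquad\|P\|=\|Q\|=1,\qquad\deg Q=e^n,\]
with $|Q(X)|=\|X\|^{e^n}$ for all $x\in T$. Let $Q'$ be a product of $e^n$ of the forms $\ell_i$, in which each occurs at least $\lfloor e^n/u\rfloor$ times. Then
\[\sup_T|PQ'|_F\leq p^{-\lfloor e^n/u\rfloor}\|\ell\circ F^n\|_F,\]
which tends to $0$ as $n\to\infty$, by \eqref{eq:iterates}. But $\|F\|=1$ implies $G_F(X)\leq\log\|X\|$, and so $\|PQ'\|_F\geq\|PQ'\|=1$. Again $T$ is deficient, which is a contradiction.
\end{proof}

The following lemma is the only place where we use the fact that our point is critical.

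\begin{lemma}\label{lem:local}
Let $L/\QQ_p$ be finite, let $F$ be a lift of $f\in L(z)$, and let $c\in\PP^1(L)$ be a critical point of $f$. Then the forward orbit of $c$ is deficient for $F$.
\end{lemma}

\begin{proof}
Suppose not. The closure $T$ of the orbit is a compact subset of $\PP^1(L)$ which is not deficient, and so $J\subseteq T\subseteq\PP^1(L)$ by Lemma~\ref{lem:julia}. In particular the Fatou set $\Omega$ is connected. It is completely invariant and contains $\PP^1(\CC_p)\setminus\PP^1(L)$, so $f$ is not injective on it. By (R2), every orbit in $\Omega$ converges to an attracting fixed point. After enlarging $L$ and changing coordinates over $L$, we may take this point to be $\infty$. Then $J$ is a compact subset of $L$.

If $c$ were in $\Omega$ we would have $T\subseteq\Omega$, which is impossible since $J$ is not empty. So $c\in J$. Any preimage of $c$ lies in $J\subseteq T$, and applying $f$ shows that
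\begin{equation}\label{eq:recurrent}
c\in\overline{\{f^n(c):n\geq 1\}}.
\end{equation}
A periodic critical point is attracting, so $c$ is not periodic. Hence, by \eqref{eq:recurrent}, $c$ is not an isolated point of $J$.

Next we show that small disks meeting $J$ can be pulled back indefinitely. Recall that a rational function with no pole on a closed disk $\Dbar(x,r_0)$ is given there by a power series $\sum a_i(z-x)^i$. If it is not constant, then for $r\leq r_0$ in $|\CC_p^*|$ it maps $\Dbar(x,r)$ onto $\Dbar(a_0,\varphi(r))$, where
\[\varphi(r)=\max_{i\geq 1}|a_i|r^i.\]
The function $\varphi$ is continuous and strictly increasing, and $r\in|\CC_p^*|$ if and only if $\varphi(r)\in|\CC_p^*|$. All radii below belong to $|\CC_p^*|$.

Choose $r_0$ so that $f$ has no pole in any of the finitely many disks $\Dbar(x,r_0)$ with $x\in J$, and choose $t_0$ smaller than the radii of all of their images. For $r>0$, let $J_r$ be the union of the finitely many open Berkovich disks of radius $r$ centred at points of $J$. We claim that there is an $r'>0$ with
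\begin{equation}\label{eq:pullback}
f^{-n}(J_{r'})\subseteq J_{t_0}\qquad\text{for all }n\geq 0.
\end{equation}
To see this, let $C$ be the complement of $J_{t_0}$, a compact subset of $\Omega$. Let $V$ be an open Berkovich disk about $\infty$ with $f(V)\subseteq V$ and $\overline{V}\subseteq\Omega$. The open sets $f^{-n}(V)$ increase and cover $C$, so $f^n(C)\subseteq V$ for all large $n$. Thus the sets $f^n(C)$ all lie in one compact subset of $\Omega$. That subset is disjoint from $J_{r'}$ for small $r'$, which proves \eqref{eq:pullback}.

Call a disk $D=\Dbar(x,t)$, with $x\in J$, \emph{admissible} if $f^n(D)\subseteq J_{r'}$ for some $n\geq 0$. By \eqref{eq:pullback} an admissible disk lies in $J_{t_0}$. A disk in $\CC_p$ is not covered by finitely many disks of smaller radius, so $t\leq t_0$. By the choice of $t_0$, if $D$ is admissible and $x'\in J$ has $f(x')\in D$, then $f$ maps some disk about $x'$ onto $D$, and this disk is again admissible. By induction, whenever $x'\in J$ and $f^n(x')\in D$, there is an admissible disk about $x'$ which $f^n$ maps onto $D$.

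Now let $\mathcal{R}$ be the set of numbers $t=|z-c|$, with $z\in J\setminus\{c\}$, for which $\Dbar(c,t)$ is admissible. This set is infinite because $c$ is not isolated in $J$. It lies in the discrete group $|L^*|$, so we may choose $t_1<t_2$ in $\mathcal{R}$ with $t_2/t_1$ as small as possible. By \eqref{eq:recurrent} there is an $n\geq 1$ with $|f^n(c)-c|\leq t_1$, and so $f^n$ maps some admissible disk $\Dbar(c,r_2)$ onto $\Dbar(c,t_2)$. Since $c$ is critical, on this disk we have
\[f^n(z)=f^n(c)+\sum_{i\geq 2}a_i(z-c)^i.\]
Let $\varphi(r)=\max_{i\geq 2}|a_i|r^i$, so that $\varphi(r_2)=t_2$, and define $r_1<r_2$ by $\varphi(r_1)=t_1$.

For $j=1,2$, the disk $\Dbar(c,t_j)=\Dbar(f^n(c),t_j)$ contains two points of $J$ at distance $t_j$ from each other. One of them is at distance exactly $t_j$ from $f^n(c)$. That point has a preimage $w\in\Dbar(c,r_j)$ under $f^n$. We have $w\in J$ by complete invariance, and $|w-c|=r_j$ because $\varphi$ is strictly increasing. Thus $r_1,r_2\in\mathcal{R}$. But
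\[\frac{t_2}{t_1}=\frac{\varphi(r_2)}{\varphi(r_1)}\geq\left(\frac{r_2}{r_1}\right)^2>\frac{r_2}{r_1},\]
contrary to the choice of $t_1$ and $t_2$.
\end{proof}

Our last lemma lets us pass from a point of moduli space to a map.

\begin{lemma}\label{lem:models}
There are constants $B$ and $C_0$ such that every $\alpha\in\Md(\Qbar)$ is represented by a map $f$ with $h(f)\leq C_0(h(\alpha)+1)$ which is defined, together with its critical points, over an extension of $\QQ(\alpha)$ of degree at most $B$.
\end{lemma}

\begin{proof}
Let $\Rat_d\subseteq\PP^{2d+1}$ be the space of maps of degree $d$. The quotient map $\pi:\Rat_d\to\Md$ is a surjective morphism of varieties over $\QQ$. Given an irreducible closed subvariety of $\Md$, take a closed point in the fibre of $\pi$ over its generic point and spread it out. This gives a dense affine open subset $V$ of the subvariety, and a locally closed $W\subseteq\Rat_d$ lying in a standard affine chart, such that $\pi:W\to V$ is finite and surjective. By noetherian induction, finitely many such $V$ cover $\Md$.

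The affine coordinates on $W$ satisfy monic equations with coefficients in $\QQ[V]$. At a point $\alpha\in V(\Qbar)$ these coefficients lie in $\QQ(\alpha)$ and have height $O(h(\alpha)+1)$. So any $f\in W$ above $\alpha$ has height $O(h(\alpha)+1)$ and bounded degree over $\QQ(\alpha)$. Adjoining the critical points multiplies this degree by at most $(2d-2)!$.
\end{proof}

\section{Proof of the main results}

We begin with Theorem~\ref{th:orbit}. Let $M$ be as in \eqref{eq:M}, and fix $R\geq 2M/\rho$ with $\exp(R)$ an integer. Let $\mathcal{B}$ be the set of pairs $(F,c)$ in which $F$ is a lift with coefficients in $L$ and $m(F)\leq R$, and $c\in\PP^1(L)$. The conditions on $F$ read
\[1\leq\|F\|^{2d+1}\leq\exp(R)\,|\Res(F)|,\]
and they imply $\|F\|\leq\exp(R)$. So $\mathcal{B}$ is compact. Let $\mathcal{K}\subseteq\mathcal{B}$ be the closed subset on which $c$ is a critical point, that is, on which the Jacobian determinant of $F$ vanishes at $c$.

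For each $s\geq 1$, let $\gamma_s$ be the constant which Lemma~\ref{lem:det} attaches to $s$ and $R$. Choose $k_s=d^{n_s}-1$, large enough for that lemma to apply, and choose $\epsilon_s>0$, in such a way that
\begin{equation}\label{eq:choice}
\frac{2}{\gamma_s}\left(\frac{n_s(M+\log d)}{k_s}+\epsilon_s\right)\leq\frac{\rho}{2^{s+1}}.
\end{equation}
Let $U_s$ be the set of $(F,c)\in\mathcal{B}$ such that $\{c,f(c),\ldots,f^{k_s}(c)\}$ is $s$-deficient for $F$. For fixed $\Phi$ and $z$, the inequality \eqref{eq:deficient} for this finite set is an open condition on $(F,c)$, by Lemma~\ref{lem:green}. So $U_s$ is open. By Lemma~\ref{lem:local} the sets $U_s$ cover $\mathcal{K}$, and hence
\begin{equation}\label{eq:cover}
\mathcal{K}\subseteq U_1\cup\cdots\cup U_{s_0}
\end{equation}
for some $s_0$. We take
\[N=\max_{s\leq s_0}k_s,\qquad\epsilon=d^{-N}\min_{s\leq s_0}\epsilon_s.\]

Let $K$, $f$, and $c$ be as in the theorem, and suppose that the orbit of $c$ has more than $N$ points. Then $c,f(c),\ldots,f^N(c)$ are distinct, and each has canonical height less than $d^N\epsilon$. Let $F$ be a lift of $f$ over $K$ with a coefficient equal to $1$. The terms of the sum \eqref{eq:M} are non-negative, so the proportion of embeddings $\sigma:K\to\CC_p$ with $m(\sigma F)>R$ is at most $M/R\leq\rho/2$. Since $\rho_L(K)\geq\rho$, we have $(\sigma F,\sigma c)\in\mathcal{K}$ for a proportion at least $\rho/2$ of the embeddings. On the other hand, for each $s\leq s_0$, Lemma~\ref{lem:global} and \eqref{eq:choice} show that $(\sigma F,\sigma c)\in U_s$ for a proportion at most $\rho/2^{s+1}$. By \eqref{eq:cover},
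\[\frac{\rho}{2}\leq\sum_{s=1}^{s_0}\frac{\rho}{2^{s+1}}<\frac{\rho}{2},\]
which is absurd.

The numbers $k_s$ and $\epsilon_s$ are computable, so to complete the proof we need only compute an $s_0$ for which \eqref{eq:cover} holds. Enumerate the pairs $(\Phi,z)$ with algebraic coefficients and coordinates, using a fixed embedding $\Qbar\subseteq\CC_p$. These pairs are dense, so they suffice to witness \eqref{eq:deficient}. At stage $j$, divide $\mathcal{B}$ into its finitely many residue classes modulo $p^j$. Call a class \emph{settled} if it lies in a class settled earlier, or if calculation to this precision shows one of two things: that the Jacobian determinant of $F$ is non-zero at $c$ throughout the class, or that one of the first $j$ pairs $(\Phi,z)$ places the whole class in $U_{\deg\Phi}$. Lemma~\ref{lem:green} provides the error bounds needed for the second test. Both tests are strict inequalities, and every point of $\mathcal{B}$ lies either outside $\mathcal{K}$ or in some $U_s$. So every point lies in a class which is settled at some stage. By compactness there is a stage at which all classes are settled, and we may take for $s_0$ the largest degree of a form used up to then. This proves Theorem~\ref{th:orbit}.

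To deduce Theorem~\ref{th:main} we use two further results. The first is Ingram's theorem \cite[Theorem~1]{ingram:rat} that there is a constant $C_1$ with
\begin{equation}\label{eq:ingram}
h(\alpha)\leq C_1(\hcrit(\alpha)+1)
\end{equation}
for all $\alpha\in\Md(\Qbar)$ which are not flexible Latt\`es. The second is Thurston's rigidity theorem (see \cite{dh}, and \cite{bijl} for this form of it): apart from the flexible Latt\`es maps, only finitely many classes in $\Md$ have all critical orbits of size at most a given $N$.

Suppose that $\alpha$ is not flexible Latt\`es, that $\hcrit(\alpha)<1$, and that $\rho_L(\alpha)\geq\rho$. By \eqref{eq:ingram} and Lemma~\ref{lem:models}, $\alpha$ is represented by a map $f$ of height at most $H=C_0(2C_1+1)$, defined along with its critical points over a field $K$ with $[K:\QQ(\alpha)]\leq B$. The field $L$ has only finitely many extensions of degree at most $B$ in $\CC_p$, so their compositum $L'$ is finite over $\QQ_p$. Any embedding $K\to\CC_p$ which takes $\QQ(\alpha)$ into $L$ takes $K$ into $L'$, and so $\rho_{L'}(K)\geq\rho$. Let $N$ and $\epsilon\leq 1$ be given by Theorem~\ref{th:orbit} for $d$, $L'$, $\rho$, and $H$. If $\hcrit(\alpha)<\epsilon$, then every critical point of $f$ has canonical height less than $\epsilon$, and so has at most $N$ points in its orbit. Thus $\alpha$ is post-critically finite, and Thurston's theorem confines it to a finite set. This proves Theorem~\ref{th:main}.

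For Corollary~\ref{cor:fields}, suppose that the local degrees of $E$ at $p$ are at most $D$. Let $L_D$ be the compositum of the extensions of $\QQ_p$ of degree at most $D$. Then $\rho_{L_D}(\alpha)=1$ for all $\alpha\in\Md(E)$. Theorem~\ref{th:main} gives the first claim, and shows that $\hcrit(\alpha)\geq\epsilon$ if $\alpha\in\Md(E)$ is not post-critically finite. For these $\alpha$, the inequality \eqref{eq:ingram} yields $h(\alpha)\leq C_1(1+\epsilon^{-1})\hcrit(\alpha)$, and the second claim follows.

For Corollary~\ref{cor:primes}, put $K_j=\QQ(\alpha_j)$ and fix $D\geq 1$. At most $[K_j:\QQ]/D$ primes of $K_j$ above $p$ have local degree greater than $D$. Each of the others comes from an embedding $K_j\to L_D$, so there are at most $\rho_{L_D}(\alpha_j)[K_j:\QQ]$ of them. By Theorem~\ref{th:main} we have $\rho_{L_D}(\alpha_j)\to 0$. Since $D$ is arbitrary, the corollary follows.

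Finally we prove Corollary~\ref{cor:effective}. A class $\alpha$ of polynomials has at least one and at most $d-1$ monic centred representatives $f$, and these are permuted by the Galois group of $\Qbar/\QQ(\alpha)$. So $f$ and its critical points are defined over an extension of $\QQ(\alpha)$ of degree at most $d!$. By the main theorem of \cite{ingram:poly}, there is an effectively computable $C_2$, depending only on $d$, such that
\[h(f)\leq(2d-1)(\hcrit(f)+C_2).\]
In the proof of Theorem~\ref{th:main} we may therefore take $B=d!$ and $H=(2d-1)(1+C_2)$, and then $L'$, $N$, and $\epsilon$ are computable. The monic centred polynomials whose critical orbits have at most $N$ points form a finite set. This set is described by explicit equations over $\QQ$ in the coefficients and the critical points, and so it can be listed by elimination. For each class $\alpha$ on the list, we compute $\rho_L(\alpha)$ by counting the roots in $L$ of a defining polynomial of $\QQ(\alpha)$.

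\section{Examples}\label{sec:examples}

The algorithm above comes with no bound on its running time, and we do not obtain an explicit rate of decay in Corollary~\ref{cor:primes}. In place of computations, we give three examples showing that hypotheses of our theorems cannot be dropped.

First, the point $c$ in Theorem~\ref{th:orbit} must be critical. Consider the well-known example
\[f(z)=\frac{z^p-z}{p}.\]
By Hensel's lemma, every point of $\ZZ_p$ has $p$ distinct preimages in $\ZZ_p$. The iterated preimages of the fixed point $0$ are therefore totally $p$-adic, and they have canonical height $0$ and arbitrarily long orbits. The situation over abelian extensions is different: there, Zhang's finiteness theorem for non-isotrivial one-parameter families of polynomials \cite[Theorem~1.3]{zhang} applies to any marked point which is not persistently preperiodic.

Second, in Corollary~\ref{cor:fields} it is not enough to bound only the ramification indices, or only the residue degrees. Let $P_n(c)\in\ZZ[c]$ be the $n$th iterate of $0$ under $z^2+c$. As Gleason observed, $P_n'\equiv 1\pmod 2$. So the $2^{n-1}$ roots of $P_n$ are distinct and generate fields unramified at $2$. On the other hand, for $n\geq 2$ the polynomial $P_n+P_{n-1}$ is congruent to $c^{2^{n-1}}$ modulo $2$, and its term of lowest degree is $2c$. So $(P_n+P_{n-1})/c$ is an Eisenstein polynomial, and each of its roots generates a field in which $2$ is totally ramified. These roots satisfy $P_{n+1}(c)=P_n(c)$, so in both cases $z^2+c$ is post-critically finite.

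Third, the condition $\rho_L(\alpha)\geq\rho$ in Theorem~\ref{th:main} cannot be relaxed to $\rho_L(\alpha)>0$. The reason is the kind of $p$-adic bifurcation studied in \cite{rl, bi}. Take $p=2$ and
\[f_t(z)=\frac{27t}{4}\,z(1-z)^2,\qquad|t-1|_2\leq\frac12.\]
The finite critical points are $1$, which maps to the fixed point $0$, and $1/3$, which maps to $t$. Let $g(u)=u+\cdots\in\ZZ[[u]]$ be the compositional inverse of $z(1-z)^2$, and define
\[w_0(t)=1,\qquad w_n(t)=g\left(\frac{4w_{n-1}(t)}{27t}\right).\]
Each $w_n$ is a power series in $t-1$ over $\QQ_2$, convergent on our disk, with $|w_n(t)|_2=4^{-n}$ and $f_t^n(w_n(t))=1$. The polynomial $f_t(t)=27t^2(1-t)^2/4$ has supremum $1$ on the disk, and has two zeros there, counted with multiplicity. By the Weierstrass preparation theorem, for each $n\geq 1$ the equation $f_t(t)=w_n(t)$ has a solution $t_n$ of degree at most $2$ over $\QQ_2$, and necessarily $|t_n-1|_2=2^{-n-1}$. The maps $f_{t_n}$ are post-critically finite, and $t_n$ is algebraic because it is a root of $f_t^{n+1}(t)-1$. The multipliers $27t_n/4$ at $0$ are distinct, so these maps fall into infinitely many conjugacy classes. All of them are defined over the compositum $L$ of the quadratic extensions of $\QQ_2$. By Theorem~\ref{th:main}, the proportion of the conjugates of the class of $f_{t_n}$ which lie in $\mathcal{M}_3(L)$ nonetheless tends to $0$.

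\end{document}
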